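\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Bu}{{\boldsymbol{u}}}
\newcommand{\Be}{{\boldsymbol{e}}}
\newcommand{\bBU}{\bar{{\boldsymbol{U}}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\fg}{\mathfrak g}

\begin{document}

\title[Leray's problem in a contracting nozzle]{Solvability of Leray's problem for every flux in a contracting nozzle}
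\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Leray's problem for the steady Navier--Stokes system, with no-slip wall and every positive flux, in a class of axisymmetric nozzles that join two circular pipes. The nozzle contracts slowly by an arbitrary ratio, and its shape does not depend on the flux. The solutions have no backflow and tend exponentially to the Hagen--Poiseuille flows at both ends. At large flux they contain a nonlinear boundary layer, which grows out of the upstream Poiseuille flow and relaxes to the downstream one. We describe the whole life of this layer by one solution of the hydrostatic equations. The contraction makes its profile concave, and concavity gives estimates that are uniform in the Reynolds number.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $\Omega\subset\mathbb R^3$ be an infinite nozzle whose ends approach circular pipes. The steady motion of a viscous fluid in $\Omega$ with flux $\Phi$ is governed by
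\be\label{NS}
\left\{\begin{aligned}
&(\Bu\cdot\nabla)\Bu-\Delta\Bu+\nabla p=0,\qquad {\rm div}\,\Bu=0&&\text{in }\Omega,\\
&\Bu=0&&\text{on }\p\Omega,\\
&\int_{\Sigma}u^z\,dS=\Phi&&\text{for each cross section }\Sigma .
\end{aligned}\right.
\ee
In the straight pipe of radius $R$, a solution is the Hagen--Poiseuille flow
\[
\bBU_R=\frac{2\Phi}{\pi R^4}(R^2-r^2)\,\Be_z .
\]
Leray's problem asks for a solution of \eqref{NS} that tends to the corresponding Hagen--Poiseuille flow at each end.

Amick \cite{Amick} solved it for small flux. Ladyzhenskaya and Solonnikov \cite{LS} constructed solutions of \eqref{NS} for every flux, but identified their limits only when the flux is small. The case of large flux has remained open; see \cite{Galdi}. Most of the progress concerns straight domains. Local uniqueness of the plane Poiseuille flow at arbitrary flux was studied in \cite{Rabier,GGKRS}. For the circular pipe, Wang and Xie proved structural stability in the axisymmetric class, uniformly in the flux \cite{WX1}. In \cite{WX2}, the starting point of the present work, they allowed large forces and proved exponential convergence at far fields. Recently Sha, Wang and Xie obtained the following rigidity theorem.

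\begin{theorem}[{\cite[Theorem 1.1]{SWX}}]\label{thmSWX}
A bounded smooth axisymmetric solution of \eqref{NS} in a straight circular pipe with $u^z\ge0$ is the Hagen--Poiseuille flow.
\end{theorem}

A perturbation argument based on the straight pipe reaches only distortions that become weaker as $\Phi$ grows. In a fixed distorted nozzle the flow develops boundary layers and is far from any Poiseuille flow; see \cite{Smith,Williams} for the formal theory. Steady boundary layers were justified rigorously along flat walls in \cite{GM,GI,GZ,IM}. The closest result to ours is due to Gao and Xin \cite{GX}, who treated a plane convergent channel with a sink at its vertex. None of these flows has Poiseuille ends. To our knowledge, no nozzle other than a straight one was known in which Leray's problem with no-slip wall is solvable for all large fluxes.

The purpose of this paper is to give a class of such nozzles. Let $R\in C^\infty(\mathbb R)$ satisfy, for some positive constants $c$ and $C_k$,
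\be\label{hypR}
\begin{gathered}
R(-\infty)=1,\qquad R(+\infty)=R_+\in(0,1),\\
-R'(x)\ge c\,e^{-|x|},\qquad |R^{(k)}(x)|\le C_ke^{-|x|}\quad(k\ge1).
\end{gathered}
\ee
An example is $R(x)=(1+R_+e^x)/(1+e^x)$. In cylindrical coordinates, put
\[
\Omega_\ve=\{r<R(\ve z)\}.
\]

\begin{theorem}\label{main}
Assume \eqref{hypR}. There is $\ve_0>0$, depending only on $R$, such that for $0<\ve\le\ve_0$ and for \emph{every} $\Phi>0$ the problem \eqref{NS} in $\Omega_\ve$ has a smooth axisymmetric solution without swirl with the following properties.
\begin{enumerate}
\item[(i)] $u^z>0$ in $\Omega_\ve$.
\item[(ii)] $\Bu-\bBU_1$ as $z\to-\infty$, and $\Bu-\bBU_{R_+}$ as $z\to+\infty$, decay exponentially together with their first and second derivatives.
\item[(iii)] As $\Phi\to\infty$ with $\ve$ fixed, $\Bu/\Phi$ converges locally uniformly in $\Omega_\ve$ to an Euler flow whose speed is positive at every point of the wall.
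\end{enumerate}
\end{theorem}

\begin{remark}
The number $\ve_0$ is independent of $\Phi$, and $R_+$ may be arbitrarily small. Thus a single domain carries a solution of Leray's problem at all Reynolds numbers. By (iii), these solutions are not small perturbations of Poiseuille flows.
\end{remark}

\begin{remark}
Leray's problem for a general nozzle is not settled here. We need the flow to run in the direction of the contraction and to remain attached to the wall. Some lower bound on $-R'$ is natural for this. If the inlet of a contracting nozzle is exactly straight, Hopf's lemma shows that the Euler flow \eqref{Euler} below runs backwards along the straight part of the wall.
\end{remark}

The main difficulty is that the boundary layer changes its nature along the nozzle. Far upstream the Euler slip tends to zero, and the pressure is determined by the layer itself. The layer then becomes a thin Prandtl layer, and at distance of order $\Phi$ it fills the pipe again. We treat all these regimes at once by solving the hydrostatic equations with unknown pressure. The key observation is that a contracting wall keeps the velocity a concave function of $r^2$, and that the linearization at such a profile has a nonnegative energy form. We work in von Mises variables, as in Oleinik's theory \cite{OS}. The quotient by the background velocity, the accompanying Hardy inequality and the use of a decreasing weight come from Guo and Iyer \cite{GI} and Gao and Zhang \cite{GZ}.

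Section \ref{sec2} introduces the stream function and the local scales. Section \ref{sec3} treats the hydrostatic problem and its linearization. Approximate solutions of arbitrary order are built in Section \ref{sec4}, and the linearized Navier--Stokes operator is inverted in Section \ref{sec5}. Theorem \ref{main} is proved in Section \ref{sec6}. Appendix \ref{app} contains two elementary lemmas.

\section{Stream function formulation and local scales}\label{sec2}

Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $R$ and on the orders of differentiation and decay involved. They do not depend on $\ve$, $\Phi$ or the point.

\subsection{Stream function formulation}
Put
\[
\nu=\frac{\pi}{4\Phi},\quad \mu=\frac\nu\ve,\quad x=\ve z,\quad y=-\frac{r^2}2,\quad a=\frac{R^2}{2},\quad n=y+a .
\]
The wall is $y=-a$ and the axis is $y=0$. We look for $\nu u^z=\psi_y$ and $\nu ru^r=\psi_z$, with $\psi$ smooth in $(z,y)$. Set
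\[
\Lambda=\p_y^2+r^{-2}\p_z^2,\qquad J(f,g)=f_yg_z-f_zg_y .
\]
The azimuthal vorticity is $r\Lambda\psi/\nu$. Since $\Omega_\ve$ is simply connected, \eqref{NS} reduces to
\begin{gather}
\cN(\psi):=J(\psi,\Lambda\psi)-\nu\Lambda(r^2\Lambda\psi)=0,\label{eqpsi}\\
\psi=\psi_y=0\ \text{ on the wall},\qquad \psi=\tfrac18\ \text{ on the axis}.\label{bc}
\end{gather}
If $r$ is regarded as the radial variable of $\mathbb R^4$, then $\Lambda(r^2f)=\Delta_5f$, where $\Delta_5$ is the Laplacian of $\mathbb R^4\times\mathbb R$.

Replacing $\Lambda$ by $\p_y^2$ in $\ve^{-1}\cN$ gives the hydrostatic operator
\[
\cN_0(\Psi)=\Psi_y\Psi_{xyy}-\Psi_x\Psi_{yyy}-\mu(r^2\Psi_{yy})_{yy}.
\]
Its inviscid solution with the Poiseuille inflow is
\be\label{psi0}
\psi_0=\frac{n^2}2+sn=\frac18+(a+s)y+\frac{y^2}2,\qquad s=\frac{1-4a^2}{8a}.
\ee
Note that $a+s=(\frac14+s^2)^{1/2}$. In terms of the slip $s$, the condition \eqref{hypR} reads
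\be\label{hyps}
s\asymp\min\{1,e^x\},\qquad s'\asymp e^{-|x|},\qquad |s^{(k)}|\lesssim e^{-|x|}\quad (k\ge1).
\ee

\subsection{Local scales}
Let $\lambda(x)=1+\log(1+e^x)$. The axial length $\ell$, the thickness $\delta$ and the velocity $\sigma$ of the layer are defined by
\be\label{scales}
\frac1\ell=\frac1\lambda+\mu,\qquad \sigma=s+\delta,\qquad \sigma\delta^2=\mu\ell .
\ee
We also write
\[
Y=\frac n\delta,\quad \Theta=\sigma\delta,\quad \alpha=\Big(\frac s\sigma\Big)^{1/2},\quad\beta=\frac\ell\lambda=1-\mu\ell,\quad\gamma=\frac\delta\sigma .
\]
Since $\ell'=\beta^2\lambda'$ and $\Theta^2=\mu\ell\sigma$, the functions $\ell,s,\sigma,\Theta$ are nondecreasing. For $f\in\{\ell,s,\delta,\sigma\}$ and $k\ge1$,
\be\label{slow}
|(\ell\p_x)^k\log f|\lesssim1,\qquad |\ell\p_x\log f|\lesssim\beta,\qquad|\ell\beta'|\le\beta^2 .
\ee
Moreover
\be\label{growth}
\ell\,\p_x\log(s\Theta)\gtrsim1\ \text{ where }\beta\ge\tfrac12,\qquad \delta\asymp\sigma\asymp1\ \text{ where }\beta\le\tfrac12 .
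\ee
If $\ve,\nu\le1$, then $\nu^{1/2}\lesssim\delta\le(\mu\ell)^{1/3}$ and
\be\label{gain}
\frac\ve\ell\le\ve+\nu,\qquad \fg:=\frac{\ve^2\delta}{\ell^2}\le\ve^2\mu^{1/3}(1+\mu)^{5/3}\lesssim\nu^{1/3}.
\ee

Let $f$ be a family of functions of $(x,n)$, depending on the parameters. We write $f\in\cS$ if
\[
|(\ell\p_x)^k(\delta\p_n)^jf|\lesssim\alpha(1+Y)^{-N}\qquad\text{for all }k,j,N .
\]
We write $f\in\cP$ if each of these derivatives is bounded by a polynomial in $Y$. Then $\cP\cdot\cS\subset\cS$. For $n\ge a/2$ one has $Y\asymp1/\delta$, so powers of $\delta$ are harmless there in estimates of elements of $\cS$.

\section{Uniform estimates for the hydrostatic problem}\label{sec3}

In this section $\mu>0$ is arbitrary and $s$ is any function satisfying \eqref{hyps}. For a stream function $\Psi$, put
\[
U=\Psi_y,\quad\omega=U_y,\quad D=\p_x-\frac{\Psi_x}U\p_y,\quad Z=\ell D,\quad w=\frac{DU}U=\Big(\frac{\Psi_x}U\Big)_y .
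\]
We also use the value $\psi\in[0,\frac18]$ of $\Psi$ as a coordinate. Then $D$ is $\p_x$ at fixed $\psi$, and $Z=\p_t$ with $dt=dx/\ell$. The equation $\cN_0(\Psi)=0$ is equivalent to
\be\label{hyd}
U^2w=P(x)+\mu(r^2\omega)_y
\ee
for some function $P$. Its vorticity form is
\be\label{vort}
D\omega=\mu\big[r^2(U\omega_\psi)_\psi-4\omega_\psi\big]=\frac{\mu(r^4\omega_y)_y}{r^2U}.
\ee
The conditions \eqref{bc} give $\int w\,dy=-a'$. Integrals in this section are over a cross section, and $\omega_w$ denotes the value of $\omega$ on the wall.

\begin{pro}\label{prohyd}
There is a smooth solution $\Psi$ of $\cN_0(\Psi)=0$ and \eqref{bc}, defined for all $x\in\mathbb R$, such that
\[
\omega_y\le0,\qquad\omega\ge1,\qquad\omega-1\in\frac\sigma\delta\cS,\qquad U\asymp\sigma\min\{Y,1\}+n .
\]
Where $\beta\le\frac12$, the functions $\ell w$ and $\omega_y$, and all their derivatives $(\ell\p_x)^k\p_n^j$, are $O(\beta^{1/4})$.
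\end{pro}

\begin{pro}\label{prolin}
For every $G\in\frac{\sigma^2}{\ell\delta}\cS$ there is a solution of $\cN_0'(\Psi)\phi=G$ with $\phi_{yy}\in\frac\sigma\delta\cS$, such that $\phi=\phi_y=0$ on the wall and $\phi=0$ on the axis.
\end{pro}

To prove Proposition \ref{prohyd}, we multiply $\frac12-a$ by a nondecreasing cutoff that vanishes for $x\le x_0$ and equals one for $x\ge x_0+1$. We take $x_0$ so negative that $s<\delta$ for $x\le x_0+1$, and we keep the scales of the original profile. The solution is $n^2/2$ for $x\le x_0$. All estimates will be independent of $x_0$, so that we can let $x_0\to-\infty$ at the end.

\subsection{Local existence}
We use the following result from \cite[Chapter 8]{Lunardi}. Let $X_1\subset X_0$ be densely embedded Banach spaces, and let $\mathcal G$ be a smooth map from an open subset of $\mathbb R\times X_1$ to $X_0$. Suppose that $\p_W\mathcal G$ is everywhere a sectorial operator with domain $X_1$. Then $W_x=\mathcal G(x,W)$ is locally solvable, and the solution is smooth in $x$ after the initial time. It can be continued while it is uniformly continuous in $X_1$ and stays away from the boundary of the open set.

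\begin{lemma}\label{local}
The hydrostatic problem has a local smooth solution. It can be continued as long as $U/n$ has a positive lower bound and all derivatives of $U$ stay bounded.
\end{lemma}

\begin{proof}
Constants in this proof need not be uniform. Write $\varsigma=\sqrt{2\psi}=(1-|X|^2)/2$ with $X$ in the unit disc. The unknown is the positive radial function $W=\varsigma/U=\p y/\p\varsigma$, subject to $\int W\,d\varsigma=a$. Among radial functions, let
\[
X_0=\{f:\varsigma f\in L^2\},\qquad X_1=\Big\{f\in H^2:\int f\,d\varsigma=0\Big\}.
\]
The mean is not continuous on $X_0$, so $X_1$ is dense.

Since $\omega=W^{-2}-\varsigma W^{-3}W_\varsigma$, the function $(r^2\omega)_y$ lies in $L^2$, and in $H^1+\varsigma L^2$ near the wall. Such a function $F$ has a wall value. Let $[F]$ denote $F$ minus this value. Then \eqref{hyd} reads
\[
W_x=-\mu WU^{-2}[(r^2\omega)_y],\qquad W-2a\in X_1 .
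\]
By Hardy's inequality, the right side is a smooth map from $H^2$ to $X_0$. Write a variation of $W$ as $-Wf$, so that $\int f\,dy=0$. The derivative of the map is then $\mu A$ plus a compact operator from $H^2$ to $X_0$, where
\[
Af=U^{-2}\big[\big(r^2U^{-1}(U^2f)_y\big)_y\big].
\]
It suffices to show that $A$ is sectorial.

The equation $Af=g$ is solved by integrating once from the axis and once from the wall. The unknown wall value is fixed by $\int f\,dy=0$. Hardy's inequality then shows that $A$ is an isomorphism from its domain onto $X_0$.

Now let $\zeta f-Af=g$ with ${\rm Re}\,\zeta$ large. Put $e=\|Uf\|_2^2$ and $E=\int r^2U|f_y|^2+|f(-a)|^2+e$. Multiplication by $U^2\bar f$ gives
\[
\zeta e+\int r^2U|f_y|^2+2\int r^2\omega f\bar f_y+2(r^2\omega|f|^2)(-a)=\int U^2g\bar f .
\]
Take the real part, integrate the third term by parts and use \eqref{H1}. This gives $E\lesssim\|Ug\|_2e^{1/2}$.

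For the imaginary part, split the third term at $n=d:=\eta|\zeta|^{-1/3}$. The part $n>d$ is $O(d^{-3/2}(eE)^{1/2})$. Since $\int_{n<d}|f_y|\lesssim E^{1/2}+d^{3/2}\|f\|_{H^2}$, the other part is at most
\[
C\big(E+d^3\|f\|_{H^2}^2\big)\lesssim E+\eta^3\big(|\zeta|e+|\zeta|^{-1}\|Ug\|_2^2\big).
\]
For small $\eta$ we obtain $|\zeta|\,\|Uf\|_2\lesssim\|Ug\|_2$. As $\zeta-A$ has index zero, $A$ is sectorial. Finally, smoothness in $y$ follows from smoothness in $x$ by integrating \eqref{hyd} repeatedly.
\end{proof}

\subsection{Concavity and thickness of the layer}

\begin{lemma}\label{concave}
One has $\omega_y\le0$, $\omega\ge1$ and $P\ge2\mu\omega_w$.
\end{lemma}

\begin{proof}
Work on a compact interval on which $\omega>0$. By \eqref{vort}, the function $S=r^4\omega_y$ satisfies
\[
DS=\mu r^4\Big(\frac{S_y}{r^2U}\Big)_y+\Big(w+\frac{2Dr^2}{r^2}\Big)S .
\]
The last coefficient is bounded, and $S$ vanishes initially and on the axis. So for large $C$, a positive maximum of $e^{-Cx}S$ can be attained only on the wall.

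Suppose this happens. On that cross section $S\le S_w$, where $S_w>0$ is the wall value. By \eqref{hyd}, $U^2w=\mu\int_{-a}^yr^{-2}S_y$. Put $K(y)=r^{-2}\int_y^0U^{-2}$. This is half the mean of a decreasing function, so $K'\le0$. Since $K=O(1/n)$ and $S_y=O(n)$, we obtain
\[
-\frac{a'}\mu=\int KS_y\,dy=-K(0)S_w-\int K'(S-S_w)\,dy<0 .
\]
This contradicts $a'\le0$. Hence $\omega_y\le0$.

On the axis $UD\omega=-4\mu\omega_y\ge0$. Therefore $\omega\ge1$, and the condition $\omega>0$ persists. Evaluating \eqref{hyd} on the wall gives the bound for $P$.
\end{proof}

The flux condition gives $\int(a-n)(\omega-1)\,dn=sa$, with $\le$ where the cutoff acts. Both factors are nonincreasing, so Chebyshev's inequality yields $\int(\omega-1)\,dn\le2s$. Thus
\be\label{rough}
n\le U\le n+2s,\qquad 0\le\omega-1\le2s/n .
\ee
In particular $U\le\sqrt{2\psi}+2s$, and $\psi\ge3\Theta$ implies $Y\ge1$.

\begin{lemma}\label{barrier}
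Let $A=s/\delta$ or $A=\alpha\sigma/\delta$. Let $V$ be smooth and vanish for very negative $x$. Suppose that on $\{\psi\ge3\Theta\}$, for some $N_0$ and all $N$,
\[
|V|\lesssim A\Big(\frac\psi\Theta\Big)^{N_0},\qquad\big|ZV-\mu\ell\big[r^2(UV_\psi)_\psi-4V_\psi\big]\big|\lesssim A\Big(\frac\Theta\psi\Big)^{N}.
\]
Then $|V|\lesssim A(\Theta/\psi)^N$ there for all $N$.
\end{lemma}

\begin{proof}
Let $b=A(\Theta/\psi)^N$ with $N\ge2$, and consider the region $\psi\ge K\Theta$ with $K$ large. On cross sections that meet it, $\mu\ell=\Theta\delta\le1/(8K)$. Hence $Zb\ge cb$ by \eqref{growth}. Since $U_\psi b_\psi\le0$,
\[
\mu\ell\big[r^2(Ub_\psi)_\psi-4b_\psi\big]\lesssim\Theta\delta\Big(\frac{\sigma+\sqrt\psi}{\psi^2}+\frac1\psi\Big)b\lesssim\frac bK .
\]
So a large multiple of $b$ is a supersolution. The axis is an interior set for this operator, by \eqref{4d} below, and the maximum principle applies. For $\psi\le K\Theta$ the assertion follows from the assumed bound.
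\end{proof}

\begin{lemma}\label{profile}
One has $U\asymp\sigma\min\{Y,1\}+n$. For $Y\ge1$ and all $N$, $\omega-1\lesssim(s/\delta)Y^{-N}$.
\end{lemma}

\begin{proof}
We prove here the decay, the lower bound, and the upper bound for $Y\gtrsim1$. The upper bound for small $Y$ follows from Lemma \ref{first} and is not used before it.

Lemma \ref{barrier} applies to $\omega-1$ with $A=s/\delta$. By \eqref{rough}, the lower bound needs proof only if $s\ge\delta$ and $\delta$ is small. Let $M(n)=\int_0^n(\omega-1)$. Then $M\le U$ and $M(a)\ge s$. If $n_K$ is the point where $\psi=K\Theta$, then
\[
M(a)^2-M(n_K)^2\le2\int_{\psi>K\Theta}(\omega-1)\,d\psi\lesssim s^2/K .
\]
Thus $U(n_K)\ge s/2$ for a fixed large $K$. Concavity gives $\psi\ge nU/2$, so $n_K\lesssim\delta$. The lower bound follows because $U$ is concave and increasing. It implies $Y\lesssim\psi/\Theta\lesssim Y^2$ for $Y\ge1$, which converts decay in $\psi/\Theta$ into decay in $Y$.
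\end{proof}

\subsection{The energy inequality}
A variation $\phi=U\xi$ of $\Psi$ changes $y$ by $-\xi$ and $U$ by $U\xi_y$, at fixed $\psi$. Hence $\cN_0'(\Psi)(U\xi)=\p_y\cL\xi$, where
\[
\cL\xi=D(U^2f)-\mu\Big[\big(r^2U^{-1}(U^2f)_y\big)_y+r^2\omega_yf+2\omega_y\xi\Big],\qquad f=\xi_y .
\]
Differentiating \eqref{hyd} gives $\cL(\Psi_x/U)=P'$.

\begin{lemma}\label{energy}
If $\xi$ vanishes on the wall and on the axis, then
\[
\int f\cL\xi\,dy\ge\frac12\frac d{dx}\int U^2f^2dy+\mu\int\Big(r^2Uf_y^2+\frac18r^2|\omega_y|f^2+\frac23f^2\Big)dy .
\]
\end{lemma}

\begin{proof}
Since $dy=d\psi/U$, one has $\int fD(U^2f)=\frac12\frac d{dx}\int U^2f^2+\frac32\int U^2wf^2$. Insert \eqref{hyd} and integrate the viscous term by parts. This gives
\begin{align*}
\int f\cL\xi={}&\frac12\frac d{dx}\int U^2f^2+\mu\int r^2Uf_y^2+\mu(r^2\omega f^2)(-a)\\
&+\int\Big(\frac32P-\mu\omega+\frac\mu2r^2|\omega_y|\Big)f^2-2\mu\int\omega_y\xi f .
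\end{align*}
By Lemma \ref{concave}, $\frac32P-\mu\omega\ge2\mu\omega_w$. Also $\xi^2\le\frac{r^2}2\int f^2$ and $\int|\omega_y|\le\omega_w$. Hence
\[
2\int|\omega_y\xi f|\le\frac38\int r^2|\omega_y|f^2+\frac43\omega_w\int f^2 .
\]
The lemma follows since $\omega_w\ge1$.
\end{proof}

\subsection{Estimates for the axial derivatives}
Introduce the scaled quantities
\[
u=\frac U\sigma,\qquad\tau_k=\frac\delta\sigma Z^k\omega,\qquad h_k=\frac{Z^kU^2}{2\sigma^2},\qquad v_k=\frac{h_k}{u^2},
\]
and put $\tau=\tau_0=u_Y$. Then $\p_Yh_k=u\tau_k$ and $v_1=\ell w$. Moreover $\int_{Y\ge\eta}u^{-2}dY\le C_\eta/\gamma$. For a function $f$, set
\[
e(f)=\int u^2f^2\,dY,\qquad E(f)=e(f)+\int r^2uf_Y^2\,dY .
\]
By \eqref{H1}, $\int f^2dY\lesssim E(f)$.

Outside the layer $h_k$ is nearly constant, and we remove this constant. Fix $Y_0=R_+^2/4$, so that $r\asymp1$ for $Y\le Y_0$. Let $\chi=\chi(\psi/\Theta)$ be a fixed cutoff that vanishes for small $Y$ and equals one for $Y\ge Y_0$. Define
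\[
\cI=\int\frac\chi{u^2}\,dy\asymp\sigma,\qquad c_k=\frac1\cI\int v_k\,dy,\qquad f_k=v_k-c_k\frac\chi{u^2}.
\]
Then $f_k$ has mean zero. Write $e_k=e(f_k)$ and $E_k=E(f_k)$. We shall prove, for every $k\ge1$,
\be\label{Hk}
e_k+|c_k|\lesssim1,\qquad\int_t^{t+1}E_k\,dt\lesssim1 .
\ee

\begin{lemma}\label{first}
The estimate \eqref{Hk} holds for $k=1$. Moreover $\|\tau\|_{H^1(0,Y_0)}\lesssim1$ and $e_1+|c_1|\lesssim\beta$.
\end{lemma}

\begin{proof}
Drop the index $1$ from $f,c,e,E$. One has $c=-\ell a'/\cI$ and
\[
|Z\cI|\lesssim\int\big(|Z\chi|+\chi+\chi|v_1|\big)u^{-2}dy\lesssim\sigma(1+|c|+e^{1/2}).
\]
Hence $|c|\lesssim\beta$ and $|Zc|\lesssim\beta(1+e^{1/2})$.

The scaled form of \eqref{hyd} is $u^2f+c\chi=\pi_0+(r^2\tau)_Y$, with $\pi_0$ independent of $Y$. By concavity $\tau\le u/Y$, so integration over $(Y_0/2,Y_0)$ gives $|\pi_0|\lesssim1+e^{1/2}$. Therefore
\be\label{tau}
\|\tau\|_{H^1(0,Y_0)}+\int|\tau_Y|\,dY\lesssim1+e^{1/2}.
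\ee

Put $E^*=\int r^2(uf_Y^2+|\tau_Y|f^2)\,dY$. Let $\xi_0$ be the primitive of $c\chi/(\ell u^2)$ that vanishes on the axis, and apply Lemma \ref{energy} to $\Psi_x/U-\xi_0$. Up to a function of $x$, the source $\ell^2\sigma^{-2}\cL\xi_0$ equals
\[
\big(Zc+O(c)\big)(\chi-1)+cZ\chi-c(r^2\chi')_Y+O(c)\,r^2\tau_Y .
\]
Using \eqref{slow}, \eqref{tau} and Cauchy's inequality, we get
\be\label{e1}
Ze+C^{-1}(E^*+\mu\ell e)\le C\beta(1+e).
\ee

Next, multiply the scaled form of \eqref{hyd} by $f$. Since $f$ has mean zero and $(r^2)_Y=-2\delta$,
\[
e=\int\big(r^2\tau_Y-2\delta(\tau-\gamma)+c(1-\chi)\big)f\,dY\lesssim(1+e^{1/4})(E^*+e)^{1/2}.
\]
Here we used \eqref{tau} and $\int(\tau-\gamma)\,dY\le2$. Thus $E^*\gtrsim e^{3/2}$ when $e$ is large. As $e=0$ initially, \eqref{e1} gives \eqref{Hk}.

Since $\mu\ell=1-\beta$, the inequality \eqref{e1} now implies $Ze+e/C\lesssim\beta$. By \eqref{slow}, $Z(e/\beta)+e/(C\beta)\lesssim1$, and so $e\lesssim\beta$.
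\end{proof}

\begin{lemma}\label{higher}
The estimate \eqref{Hk} holds for all $k$.
\end{lemma}

\begin{proof}
Let $k\ge2$ and assume \eqref{Hk} for the smaller indices. Write $f,c,e,E$ for the quantities of index $k$, and put $\cA=1+\sum_{j<k}E_j$.

Apply $Z^j$ to the equation $ZU^2/2=\ell P+\mu\ell U(r^2\omega)_\psi$. This gives
\be\label{levelj}
h_{j+1}=\pi_j(x)+(r^2\tau_j)_Y+F_j,\qquad F_j=\sum_{\substack{i+l+j'=j\\ j'<j}}\frac{j!}{i!\,l!\,j'!}\,q_i\,(m_l\tau_{j'})_Y,
\ee
where
\[
q_i=\frac{Z^i(\ell U)}{\ell U},\qquad p_l=UZ^l\frac1U,\qquad m_l=Z^lr^2=2\int_y^0p_l\,dy .
\]
Give $v_i$ the weight $i$, and note that $Zv_i=v_{i+1}-2v_1v_i$. Then $q_i$ is a polynomial of weight at most $i$ with bounded coefficients. For $l\ge1$, $p_l=-v_l+Q_l$, where $Q_l$ is a homogeneous polynomial of weight $l$ in $v_1,\dots,v_{l-1}$.

\smallskip
{\it Step 1. Away from the wall.} We claim that for each $\eta>0$, on $\{Y\ge\eta\}$,
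\be\label{outer}
|\tau-\gamma|+|\tau_Y|+|\tau_j|\lesssim Y^{-N},\qquad |v_j|\lesssim u^{-2},\qquad|\p_Yv_j|\lesssim1\qquad(1\le j<k),
\ee
with constants depending on $\eta$. Regard $\varrho=(\frac18-\psi)^{1/2}\asymp r$ as the radial variable of $\mathbb R^4$. Then \eqref{vort} becomes
\be\label{4d}
Z\omega=\mu\ell(b_2\Delta_4\omega+b_1\omega_\varrho),\qquad b_2=\frac{r^2U}{4\varrho^2},\quad b_1=\frac1\varrho\Big(2-4b_2-\frac{r^2\omega}{2U}\Big).
\ee
Here $2b_2$ is $U$ times the mean of $1/U$ over $(\psi,\frac18)$. So $b_2\asymp U$ and $|b_1|\lesssim\varrho\,\omega/U$.

Take backward cylinders of small fixed length in $t$, whose radius is a small multiple of $(\mu\ell U)^{1/2}$. After rescaling, \eqref{4d} is uniformly parabolic there with bounded coefficients. By Lemma \ref{profile} and the Krylov--Safonov estimate, the H\"older norm of $\tau-\gamma$ on these cylinders is $O(Y^{-N})$.

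The coefficients are recovered from $\omega$ through $\p_\psi U^2=2\omega$, $r^2=2\int_\psi^{1/8}d\psi/U$, and one function of $t$. For this function we take the mean of $U^2$ over a fixed interval of length $\asymp\Theta$ located at $\psi\asymp\Theta$. By the induction hypothesis, its first $k-1$ derivatives are $O(\sigma^2)$. Hence the interior Schauder estimates \cite{Lieberman} can be applied $k-1$ times, each time gaining one derivative in $t$. This proves the first bound in \eqref{outer}. The others follow from $\p_Yh_j=u\tau_j$.

\smallskip
{\it Step 2. Near the wall.} We claim that there is a fixed interval $I=(0,Y_1)$, on which $\chi=0$, such that for $1\le j<k$ and $0<\eta\le Y_1$,
\be\label{inner}
\|\tau_j\|_{H^1(0,\eta)}+\|h_{j+1}-\pi_j\|_{L^2(0,\eta)}+\|v_j\|_{H^1(I)}\le C\eta\,e_{j+1}^{1/2}+C_\eta .
\ee
Argue by induction on $j$, with norms taken on $(0,\eta)$. Since $u\asymp Y$ and $v_j=u^{-2}\int_0^Yu\tau_j$,
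\[
\|F_j\|_2\le C\|v_j\|_\infty+C_\eta\le C\|\tau_j\|_\infty+C_\eta\le C\eta^{1/2}\|\p_Y\tau_j\|_2+C_\eta .
\]
Also $\|h_{j+1}\|_2\lesssim\eta e_{j+1}^{1/2}$. Integrating \eqref{levelj} over $(\eta/2,\eta)$ and using \eqref{outer} gives
\[
\eta^{1/2}|\pi_j|\le C\big(\|h_{j+1}\|_2+\|F_j\|_2\big)+C_\eta .
\]
For small $Y_1$, equation \eqref{levelj} now bounds the first two terms of \eqref{inner}. For the third, apply Hardy's inequality to
\[
(u^3\p_Yv_j)_Y=u^2(\p_Y\tau_j-2\tau_Yv_j),
\]
and use \eqref{outer} on $(\eta,Y_1)$.

Thus on $I$ the functions $v_j,\tau_j$ with $j\le k-2$ are bounded in $H^1$, while
\be\label{top}
\|v_{k-1}\|_\infty\lesssim1+e^{1/2},\qquad\|v_{k-1}\|_4\lesssim\cA^{1/2},\qquad\|f\|_4^2\le\eta E+C_\eta e .
\ee

\smallskip
{\it Step 3. The constant $c$.} Differentiating $\int d\psi/U=a$ gives
\[
c\,\cI=-Z^ka+\int Q_k\,dy .
\]
By \eqref{outer}, $|c|\lesssim1+\|Q_k\|_{L^1(I)}$. For $k\ge3$, $Q_k$ is affine in $v_{k-1}$. For $k=2$, an integration by parts gives $\|v_1\|_{L^2(I)}^2\lesssim1+\|Yv_1\|_2\|\p_Yv_1\|_2$. In both cases $\|Q_k\|_{L^1(I)}\lesssim1+\|v_{k-1}\|_{H^1(I)}$. Therefore, for every $\eta>0$,
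\be\label{ck}
|c|\le\eta e^{1/2}+C_\eta .
\ee
One more derivative produces the polynomial $ZQ_k-v_1Q_k$, which has weight $k+1$ and does not contain $v_{k+1}$. By \eqref{outer} and \eqref{top},
\[
|Zc|\lesssim1+e^{1/2}+\gamma\big(\cA^{1/2}E^{1/2}+\cA(1+e^{1/2})\big).
\]
Since $f$ has mean zero, $|\int\chi f\,dY|\lesssim\min\{E^{1/2},\gamma^{-1/2}e^{1/2}\}$. Hence
\[
\Big|Zc\int\chi f\,dY\Big|\le\eta E+C_\eta\cA(1+e).
\]

\smallskip
{\it Step 4. The energy estimate.} Multiply \eqref{levelj} with $j=k$ by $f$. One has $h_{k+1}=Zh_k+O(1)h_k$ and $h_k=u^2f+c\chi$. As in Lemma \ref{energy}, the part $u^2f$ contributes at least
\[
\frac12Ze+\int r^2uf_Y^2-Ce-C\int\big(u^2|v_1|+|(r^2\tau)_Y|\big)f^2 .
\]
The last coefficient is bounded in $L^2(I)$ and is $O(u^2)$ elsewhere, so \eqref{top} controls this integral. The part $c\chi$ is controlled by Step 3.

It remains to estimate $\int F_kf$, which we split by a cutoff supported in $\bar I$. On $I$, by \eqref{inner} and \eqref{top}, the terms with $j'=k-1$ are
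\[
\lesssim(1+\|v_1\|_4)\|\tau_{k-1}\|_{H^1}\|f\|_4\lesssim\cA^{1/2}(1+e^{1/2})E^{1/2}.
\]
In the other terms $\tau_{j'}$ is bounded in $H^1$ and its coefficient has weight at most $k$. They are
\[
\lesssim\|f\|_4^2+\cA^{1/2}(1+e^{1/2})E^{1/2}.
\]
Away from the wall, integrate by parts the terms with $j'\ge1$. By \eqref{outer} and $|m_l|\lesssim r^2$ they are $O(E^{1/2})$. The terms with $j'=0$ are $q_i(m_l\tau_Y-2\delta p_l\tau)$. There $q_k$ and $p_k$ are $O(1+|c|+|f|)$, and $m_k=O(1+e^{1/2})$. So these terms contribute $O(1+e)$. Altogether,
\be\label{ek}
Ze+C^{-1}E\le C\cA(1+e).
\ee

\smallskip
{\it Step 5. Conclusion.} Since $f$ has mean zero,
\[
e=\int(h_k-\pi_{k-1})f\,dY+c\int(1-\chi)f\,dY .
\]
Split the first integral by a cutoff at $Y\asymp\eta$. Use \eqref{inner} on the inner part. On the outer part use \eqref{levelj} with $j=k-1$, an integration by parts and \eqref{outer}. Together with \eqref{ck}, this gives $e\le(C\eta e^{1/2}+C_\eta)E^{1/2}$.

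Hence $E\ge Me-C_M$ for every $M$. The integrals of $\cA$ over unit intervals of $t$ are bounded. For large $M$, Gronwall's inequality applied to \eqref{ek} yields \eqref{Hk}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prohyd}]
By Lemma \ref{higher}, Step 1 applies to every order. It bounds all scaled derivatives of $\tau-\gamma$ by $CY^{-N}$ away from the wall. Near the wall, all derivatives are bounded by \eqref{inner} and repeated differentiation of \eqref{levelj} in $Y$. Since $Zn=-\int_0^nv_1\,dn\in\delta\cP$, the same bounds hold with $Z$ replaced by $\ell\p_x$ at fixed $n$. By Lemma \ref{local} the solution is global.

Now $\int|\tau-\gamma|\,dY\le2\alpha^2$. Interpolation with the bounds just obtained gives $\tau-\gamma\in\cS$. Where $\beta\le\frac12$, Lemma \ref{first} gives $\|uv_1\|_2\lesssim\beta^{1/2}$, and interpolation gives the assertion for $\ell w$. The assertion for $\omega_y$ follows from \eqref{vort} and $u\tau_1=\p_Yh_1$. Finally, let $x_0\to-\infty$ along a subsequence.
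\end{proof}

\subsection{The linearized hydrostatic problem}

\begin{proof}[Proof of Proposition \ref{prolin}]
Put $F=-\int_y^0G\in\sigma^2\ell^{-1}\cS$. We solve $\cL\xi=\pi(x)+F$ with $\xi=0$ on the wall and the axis, and set $\phi=U\xi$. As before, we may assume that $F$ vanishes for very negative $x$. The sectoriality proved in Lemma \ref{local} then gives a smooth solution with the same property.

In this proof let $\xi_k=Z^k\xi$, $f_k=\p_y\xi_k$, $e_k=e(f_k)$ and $E_k=E(f_k)$. Each $f_k$ has mean zero. Divide the inequality of Lemma \ref{energy} by $\alpha^2\sigma^2\delta=s\Theta$. By \eqref{growth},
\[
Z(e_0/\alpha^2)+C^{-1}E_0/\alpha^2\le C .
\]
This proves the case $k=0$ of
\be\label{link}
e_k+\int_t^{t+1}E_k\,dt\lesssim\alpha^2 .
\ee

Apply $Z^k$ to $\ell\cL\xi=\ell(\pi+F)$ in the variables $(t,\psi)$. Then $\ell\sigma^{-2}\cL\xi_k$ is the sum of a function of $x$, an element of $\cS$, terms $bu^2f_j$ with $j\le k$, and terms
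\[
b\big(r^2b'u^{-1}(b''u^2f_j)_Y\big)_Y,\qquad bf_j,\qquad b\tau_Y\xi_j\qquad(j<k).
\]
By Proposition \ref{prohyd}, the coefficients $b,b',b''$ are bounded together with their $Y$-derivatives.

Put $B_j=\alpha+\sum_{i\le j}E_i^{1/2}$. The equation of order $j$ has the form \eqref{levelj}, with $u^2f_{j+1}$ in place of $h_{j+1}$ and $u^{-1}(u^2f_j)_Y$ in place of $\tau_j$. Repeat Step 2 above, using $E_j$ instead of \eqref{outer} on $(\eta/2,\eta)$. This gives
\[
\|f_j\|_{H^1(0,\eta)}+\|u\p_Y^2f_j\|_{L^2(0,\eta)}\le C\eta e_{j+1}^{1/2}+C_\eta B_j .
\]
Multiply the equations of orders $k$ and $k-1$ by $f_k$. Use the last bound near the wall, and integrate by parts elsewhere. We obtain, respectively,
\[
Ze_k+C^{-1}E_k\le C(e_k+B_{k-1}^2),\qquad e_k\le\eta E_k+C_\eta B_{k-1}^2 .
\]
Hence \eqref{link} holds for all $k$.

Integrating the equations in $Y$, from the axis where $n\ge a/2$, now gives $\xi_y\in\alpha\cP$. The variation of $\omega$ at fixed $\psi$ is $V=U^{-1}(U^2\xi_y)_y$. It solves the linearization of \eqref{vort}. The source in that equation consists of $G/U$ and of terms linear in $\xi,\xi_y,\xi_{yy}$, each containing a factor $\omega_y$ or $\omega_{yy}$. So Lemma \ref{barrier} applies with $A=\alpha\sigma/\delta$, and interpolation gives $V\in\frac\sigma\delta\cS$. The proposition follows because $\phi_{yy}=V+\xi\omega_y$.
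\end{proof}

\section{Construction of approximate solutions}\label{sec4}

Since $\ve$ is fixed, the hydrostatic flow does not become exact as $\nu\to0$. We correct it by using the true Euler flow outside the layer. Put
\[
L=\ell/\ve,\qquad\kappa=\min\{\alpha,\ \beta^{1/4}+\nu^{1/3}\},
\]
so that $\nu L=\sigma\delta^2=1-\beta$. From now on, the scales are those of the effective nozzle defined in Step 1 below, and $\nabla=(\p_z,\p_y)$.

\begin{pro}\label{proapp}
There is $\ve_1>0$ with the following property. For each $N$ there is $\nu_N>0$ such that, for $\ve\le\ve_1$ and $\nu\le\nu_N$, there is a smooth $\psi^a$ satisfying \eqref{bc} and
\[
\|\cN(\psi^a)\|_{C^1}\le\nu^N,\qquad\|\psi^a\|_{C^{10}}\le\nu^{-10}.
\]
The functions $U=\psi^a_y$ and $\theta=-\psi^a_z/U$ satisfy, with constants independent of $N$,
\be\label{coef}
\begin{gathered}
U\asymp\sigma\min\{Y,1\}+n,\qquad|\nabla U|\lesssim U/n,\qquad U_y\ge\tfrac12-C\kappa\sigma/\delta,\\
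|\theta_y|+r^{-2}\big(|\theta|+L|\theta_z|\big)\lesssim\kappa/L,\\
|\nabla^2U|\lesssim\frac{\kappa\sigma}{\delta^2(1+Y)},\qquad|J(\psi^a,\Lambda\psi^a)|\lesssim\frac{\kappa\sigma^2}{L\delta(1+Y)} .
\end{gathered}
\ee
\end{pro}

\begin{proof}
{\it Step 1. The Euler flow and the effective nozzle.} Let $\psi_E$ solve
\be\label{Euler}
\Lambda\psi_E=1,\qquad\psi_E=0\ \text{ on the wall},\qquad\psi_E=\tfrac18\ \text{ on the axis}.
\ee
By \eqref{psi0}, $\Lambda\psi_0=1-\ve^2(a+s)''/2$. Lemma \ref{dirichlet} gives $\psi_E-\psi_0=O(\ve^2se^{-|x|})$, with all derivatives in $(x,y)$. Put $g=1+\ve^2R'^2$. The speed of this flow on the wall is
\be\label{slip}
\tilde s=\sqrt g\,\p_y\psi_E|_{n=0}=s+O(\ve^2se^{-|x|}).
\ee

Define $\tilde a=(\frac14+\tilde s^2)^{1/2}-\tilde s$, and define $\tilde x$ by $\tilde x(0)=0$ and $d\tilde x/dx=\sqrt g\,a/\tilde a$. For small $\ve$, the function $\tilde s(\tilde x)$ satisfies \eqref{hyps} uniformly. We call $\{-\tilde a<\tilde y<0\}$ the effective nozzle. Let $\tilde\psi_0$ and $\Psi$ be the flows \eqref{psi0} and that of Proposition \ref{prohyd} in this nozzle.

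Let $T(x,y)=(\tilde x,\tilde y)$, where $\tilde y$ is the quadratic polynomial in $y$ with
\[
\tilde y(0)=0,\qquad\tilde y(-a)=-\tilde a,\qquad\tilde y_y(-a)=g^{-1/2}.
\]
Then $dT={\rm Id}+O(\ve^2e^{-|x|})$ with all derivatives, so $T$ preserves $\cS$ and $\cP$. On the wall $\det dT=a/\tilde a=r^2/\tilde r^2$, where $\tilde r^2=-2\tilde y$.

In the coordinates $(x,n)$ one has $\Lambda=\p_n^2+\ve^2r^{-2}(\p_x+a'\p_n)^2$. So the coefficient of $f_{\tilde y\tilde y}$ in $\Lambda(f\circ T)$ equals $1$ on the wall, and equals $1+O(\ve^2e^{-|x|}n)$ for $n\le a/2$. The other terms carry a factor $\ve^2\ell^{-2}$ and have at most one normal derivative. Therefore
\be\label{comm}
\Lambda(f\circ T)-f_{\tilde y\tilde y}\circ T\in\fg\,\delta^{-2}\cS\qquad\text{if $f\in\cS$ vanishes on the axis}.
\ee

The function $d=\psi_E-\tilde\psi_0\circ T$ is $O(\ve^2e^{-|x|})$ with all derivatives. On the wall $d=d_y=0$ by \eqref{slip}, and
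\[
gd_{yy}=\Lambda d=1-\Lambda(\tilde\psi_0\circ T)=O(\ve^2se^{-|x|}).
\]
Hence $d=O(\ve^2e^{-|x|}(sn^2+n^3))$, and likewise for its derivatives. In particular,
\be\label{dE}
\psi_E-\tilde\psi_0\circ T\in\fg\,\sigma\delta\,\cP .
\ee

\smallskip
{\it Step 2. Transplanting a layer.} Let $\phi$ be defined in the effective nozzle, vanish on the wall and the axis, and satisfy $\phi_{\tilde y\tilde y}\in\frac\sigma\delta\cS$. Integrating twice from the axis gives
\[
\phi=\phi^\flat+b(\tilde x)\tilde y,\qquad\phi^\flat\in\sigma\delta\cS,\qquad|(\ell\p_x)^kb|\lesssim\alpha\sigma\delta .
\]
The function $\Lambda((b\tilde y)\circ T)$ is smooth and of size $\fg\alpha\sigma$, with all derivatives $(\ell\p_x)^k\p_y^j$. By Lemma \ref{dirichlet} there is $H$ of the same size, vanishing on the wall and the axis, with $\Lambda(H+(b\tilde y)\circ T)=0$. Let $\chi_0$ be a cutoff equal to one near $0$ and supported in $[0,Y_0)$. Set
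\[
\cK\phi=\phi\circ T+H-H_y|_{n=0}\;n\chi_0(Y).
\]
Then $\cK\phi-\phi\circ T$ vanishes on the axis, and vanishes with its gradient on the wall. By \eqref{comm},
\be\label{K}
\cK\phi-\phi\circ T\in\fg\,\sigma\delta\,\cP,\qquad\Lambda\cK\phi-\phi_{\tilde y\tilde y}\circ T\in\fg\,\frac\sigma\delta\,\cS .
\ee

Let $\psi=\psi_E+\cK\phi$. Then $\psi\in\sigma\delta\cP$ and $\Lambda\psi-1\in\frac\sigma\delta\cS$, and the constant $1$ does not contribute to $\cN$. Under $T$, the Jacobian $J$ is multiplied by $\det dT$. By \eqref{comm}, the viscous term is multiplied to leading order by $r^2/\tilde r^2$. These two factors agree on the wall. Since $\mu\sigma\delta^{-3}=\sigma^2/(\ell\delta)$, it follows from \eqref{dE} and \eqref{K} that
\be\label{transfer}
\begin{aligned}
\ve^{-1}\cN(\psi)-(\det dT)\,\cN_0(\tilde\psi_0+\phi)\circ T&\in\fg\,\frac{\sigma^2}{\ell\delta}\cS,\\
\ve^{-1}\cN'(\psi)\cK\hat\phi-(\det dT)\big(\cN_0'(\tilde\psi_0+\phi)\hat\phi\big)\circ T&\in\fg\,\frac{\sigma^2}{\ell\delta}\cS ,
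\end{aligned}
\ee
for any $\hat\phi$ of the same class as $\phi$.

\smallskip
{\it Step 3. Iteration.} The function $\psi^{(0)}=\psi_E+\cK(\Psi-\tilde\psi_0)$ satisfies \eqref{bc}. By \eqref{transfer} and \eqref{gain}, the relation
\be\label{res}
\ve^{-1}\cN(\psi^{(j)})=\nu^{(j+1)/3}(\det dT)\,G_j\circ T,\qquad G_j\in\frac{\sigma^2}{\ell\delta}\cS,
\ee
holds for $j=0$. Given \eqref{res}, solve $\cN_0'(\Psi)\phi_j=-G_j$ by Proposition \ref{prolin}, and put
\[
\psi^{(j+1)}=\psi^{(j)}+\nu^{(j+1)/3}\cK\phi_j .
\]
The new residual has three parts: the error in \eqref{transfer}, the difference between the linearizations at $\psi^{(j)}$ and $\psi^{(0)}$, and the quadratic term. Each gains a factor $\nu^{1/3}$. So \eqref{res} holds for all $j$. Since $\delta\gtrsim\nu^{1/2}$, we may take $\psi^a=\psi^{(3N+6)}$.

\smallskip
{\it Step 4. Proof of \eqref{coef}.} For $\nu\le\nu_N$, the corrections of Step 3 do not affect the constants. By construction,
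\[
U=(\Psi\circ T)_y+O\big(\ve^2n+\nu^{1/3}\sigma\min\{Y,1\}\big),
\]
which gives the bounds for $U$.

The function $\psi^a-n^2/2$ vanishes to second order on the wall. It is the sum of an element of $\sigma\delta\cS$ and of a function whose derivatives $(\ell\p_x)^k\p_n^j$ are all $O(\alpha\sigma)$. In the coordinates $(z,n)$ one has $U^2\theta_y=\psi^a_zU_n-UU_z$, and $\theta=0$ on the axis. These facts give the other bounds with $\alpha$ in place of $\kappa$. This suffices where $\beta\ge\frac12$.

Where $\beta\le\frac12$, one has $\delta\asymp\sigma\asymp1$. There $dT-{\rm Id}$ and $\psi^a-\Psi\circ T$ are $O(\nu^{1/3})$, with all scaled derivatives. The bounds with $\beta^{1/4}+\nu^{1/3}$, and $U_y\ge\frac12$, then follow from Proposition \ref{prohyd}.
\end{proof}

\section{Estimates for the linearized problem}\label{sec5}

Let $\cM=\cN'(\psi^a)$. We consider functions $\phi$ with $\phi=\phi_y=0$ on the wall and $\phi=0$ on the axis. H\"older norms are uniform norms on the five-dimensional tube $\{r<R(\ve z)\}$, and we write
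\[
\|\phi\|_*=\|\phi/r^2\|_{C^{4,1/2}} .
\]
As an operator on $\phi/r^2$, $\cM$ is $-\nu\Delta_5^2$ plus lower order terms with smooth coefficients, under Dirichlet conditions.

\begin{pro}\label{proM}
There are $M$ and $\ve_2>0$, independent of $N$, with the following property. For $\ve\le\ve_2$ and $\nu$ below a threshold depending only on $N$ and $R$, the equation $\cM\phi=G$ has a unique solution with
\[
\|\phi\|_*\le\nu^{-M}\|G\|_{C^{0,1/2}} .
\]
\end{pro}

\begin{proof}
Write $\phi=U\xi$, so that $\xi$ vanishes on the wall and the axis. In this proof $D=\p_z+\theta\p_y$, $\omega=\Lambda\psi^a$, and integrals are taken with respect to $dy\,dz$. For $z_0\in\mathbb R$ and a large constant $K$, put
\[
k=\frac{\beta^2s}{s+\nu^6},\qquad\rho(z)=\exp\Big(-K\int_{-\infty}^z\frac kL\,dz-\nu^2\sqrt{1+(z-z_0)^2}\Big).
\]
By \eqref{gain} we may assume $L\ge K^2$. Then $|\rho_{zz}|\lesssim(k/L+\nu^2)\rho$. Errors will be measured by
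\[
\cE=\int\rho\Big(\frac{\kappa+k}L+\nu^2\Big)(U^2+\sigma^2)\,\Xi^2,\qquad\Xi=|\xi_y|+\frac{|\xi_z|}r+\frac{|\xi|}{nr^2},
\]
with constants independent of $K$. We multiply the equation by $-\rho\xi$.

\smallskip
{\it Step 1. The convection terms.} Direct computation gives
\[
J(\psi^a,\Lambda\phi)+J(\phi,\omega)=UDV+\big(\xi J(\psi^a,\omega)\big)_y,
\]
where
\[
V=\Lambda\phi-\xi\omega_y=U^{-1}\big[(U^2\xi_y)_y+r^{-2}(U^2\xi_z)_z\big]-2r^{-4}\psi^a_{zz}\xi .
\]
The field $UD$ is divergence free, and $D$ is tangent to the boundary. So these terms contribute
\begin{align*}
&-\int U^2\big[\xi_y\p_yD(\rho\xi)+r^{-2}\xi_z\p_zD(\rho\xi)\big]\\
&\qquad-2\int r^{-4}U\psi^a_{zz}\,\xi D(\rho\xi)+\int\rho\,\xi\xi_yJ(\psi^a,\omega).
\end{align*}
Now $\psi^a_{zz}=-(\theta U)_z$ and $U_z=-(\theta U)_y$. By \eqref{coef}, $|\psi^a_{zz}|\lesssim\kappa r^2U/(nL^2)$. Hence the last two integrals are $O(\cE)$.

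In the first integral, use $[\p_y,D]=\theta_y\p_y$, $[\p_z,D]=\theta_z\p_y$ and $DU=-\theta_yU$, and integrate $D$ by parts. It equals
\[
-\frac12\int U^2\xi_y^2\big(\rho_z+3\rho\theta_y\big)-\frac12\int\frac{U^2\xi_z^2}{r^2}\Big(3\rho_z+\rho\theta_y-\frac{2\rho\theta}{r^2}\Big)-\int\frac{U^2\xi_z}{r^2}\big((\rho\theta)_z\xi_y+\rho_{zz}\xi\big).
\]
Thus the convection terms contribute at least
\be\label{conv}
\frac K2\int\rho\,\frac kL\,U^2\big(\xi_y^2+r^{-2}\xi_z^2\big)-C\cE .
\ee

\smallskip
{\it Step 2. The viscous term.} Green's formula gives
\[
\int\rho\xi\,\Lambda(r^2\Lambda\phi)=\int r^2\Lambda\phi\,\Lambda(\rho\xi)+2B,\qquad B=\int_{n=0}\rho r^2g^2U_y\xi_y^2\,dz\ge0 .
\]
Here
\[
r^2\Lambda\phi=r^2U\Lambda\xi+2(r^2U_y\xi_y+U_z\xi_z)+(r^2U_{yy}+U_{zz})\xi .
\]
Since $\nu\sigma/\delta^2=\sigma^2/L$, the bounds \eqref{coef} show that the quantity
\[
\cE'=\int\Big(\rho|\nabla^2U|+\big(|\rho_z|+|\rho_{zz}|\big)\frac\sigma\delta\Big)\Xi^2+\int\rho\,\frac{|\nabla^2U|^2\xi^2}{r^2U}
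\]
satisfies $\nu\cE'\lesssim\cE$. Integration by parts gives
\[
2\int\rho(r^2U_y\xi_y+U_z\xi_z)\Lambda\xi=2\int\rho U_y\xi_y^2-B+O(\cE').
\]
By Cauchy's inequality, the last term of $r^2\Lambda\phi$ and the terms with derivatives of $\rho$ contribute at most $\frac12\int\rho r^2U(\Lambda\xi)^2+C\cE'$.

Finally,
\[
r^2(\Lambda\xi)^2\ge r^2\xi_{yy}^2+2\xi_{yz}^2+2\det\nabla^2\xi .
\]
Since $U=0$ on the wall and $\xi=0$ on the whole boundary,
\[
2\int\rho U\det\nabla^2\xi=-\int\big[(\rho U)_{zz}\xi_y^2-2(\rho U)_{yz}\xi_y\xi_z+\rho U_{yy}\xi_z^2\big]=O(\cE').
\]
Use the lower bound for $U_y$, and apply \eqref{H2} to $\xi$ and $\xi_z$. The viscous term contributes at least
\be\label{visc}
C^{-1}\nu\int\rho\big(Ur^2\xi_{yy}^2+U\xi_{yz}^2+\Xi^2\big)-C\cE .
\ee

\smallskip
{\it Step 3. Absorbing the errors.} For each $\eta>0$ and small $\nu$,
\[
\kappa\le\eta\nu L+C_\eta k .
\]
Indeed, if $s\ge\nu^6$, then $k\ge\beta^2/2$ and $\nu L=1-\beta$. If $s<\nu^6$, then $\kappa\le\alpha\lesssim\nu^2$.

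By Lemma \ref{hardy}, on each cross section and for each $\eta'>0$,
\[
\frac1L\int(U^2+\sigma^2)\Xi^2dy\le\eta'\nu\int U(r^2\xi_{yy}^2+\xi_{yz}^2)\,dy+\frac{C_{\eta'}}L\int U^2\big(\xi_y^2+r^{-2}\xi_z^2\big)dy .
\]
Choose $\eta$, then $\eta'$, then $K$. The errors in \eqref{conv} and \eqref{visc} are absorbed, and we obtain
\be\label{coercive}
\nu\int\rho\big(r^2U(\Lambda\xi)^2+\Xi^2\big)+\nu B\lesssim-\int\rho\,\xi\,\cM(U\xi).
\ee

\smallskip
{\it Step 4. Solvability.} Galerkin's method and \eqref{coercive} give a weak solution with $\rho^{1/2}\phi/r^2\in H^2$ of the tube. Elliptic estimates \cite{ADN} give $\rho^{1/2}\phi/r^2\in H^4$ and local $C^{4,1/2}$ regularity. The weights for different $z_0$ are equivalent. Hence \eqref{coercive} holds for this solution with every $z_0$. It also holds for any solution with $\|\phi\|_*<\infty$, which gives uniqueness.

Since $\mu\ge\nu$,
\[
\int_{\mathbb R}\frac kL\,dz\lesssim\int_{\mathbb R}\frac{s}{s+\nu^6}\,\frac{dx}{\lambda(1+\mu\lambda)}\lesssim\log\frac1\nu .
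\]
Thus $\rho\gtrsim\nu^{CK}$ near $z_0$, while $\int\rho\,dz\lesssim\nu^{-2}$. By \eqref{coercive}, the $L^2$ norm of $\phi/r^2$ on $|z-z_0|<2$ is at most $\nu^{-C'}\|G\|_\infty$, with $C'$ independent of $N$. The coefficients of $\cM$ are bounded by fixed powers of $1/\nu$. Schauder estimates complete the proof.
\end{proof}

For bounded flux the local Poiseuille flow $\psi^P=n^2/(8a^2)$ is a sufficient approximation.

\begin{lemma}\label{moderate}
Let $\nu_0>0$. There are $c,C>0$ with the following property. Suppose that $\nu\ge\nu_0$, $R_+^2/2\le a\le\frac12$ and $\|a_z\|_{C^{10}}\le c$. Then for $G\in C^{0,1/2}$ the equation $\cN'(\psi^P)\phi=G$ has a unique solution with $\|\phi\|_*<\infty$. It satisfies
\[
\|\phi\|_{*,\,|z-z_0|<1}\le\frac C\nu\sup_{z_1}e^{-c|z_1-z_0|}\|G\|_{C^{0,1/2}(|z-z_1|<1)} .
\]
\end{lemma}

\begin{proof}
Repeat the preceding proof with $\rho=\exp(-4c\sqrt{1+(z-z_0)^2})$. Now $U\asymp n$ and $U_y\ge1$. The functions $\theta/r^2$, $\psi^P_{zz}/r^2$, $\nabla^2U$ and $J(\psi^P,\Lambda\psi^P)$ are $O(c)$, as are the derivatives of $\theta/r^2$ and of $\log\rho$. So all convection terms and all errors are at most $Cc(1+\nu)\int\rho\,\Xi^2$. For small $c$ they are absorbed by the main term of \eqref{visc}.
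\end{proof}

\section{Existence and asymptotic behavior for the nonlinear problem}\label{sec6}

\begin{proof}[Proof of Theorem \ref{main}]
The quadratic part of $\cN$ satisfies
\be\label{quad}
\|J(\phi,\Lambda\hat\phi)\|_{C^{0,1/2}}\lesssim\|\phi\|_*\|\hat\phi\|_* .
\ee

{\it Step 1. Large flux.} Take $M$ from Proposition \ref{proM} and put $N=2M+2$. By Propositions \ref{proapp} and \ref{proM} and \eqref{quad}, there is $\nu_0>0$ such that for $\nu\le\nu_0$ and $\ve\le\min\{\ve_1,\ve_2\}$, the map
\[
\phi\mapsto-\cM^{-1}\big(\cN(\psi^a)+J(\phi,\Lambda\phi)\big)
\]
is a contraction of the ball $\|\phi\|_*\le\nu^{M+1}$. Its fixed point gives a solution $\psi=\psi^a+\phi$ of \eqref{eqpsi}--\eqref{bc}. The number $\nu_0$ does not depend on $\ve$.

\smallskip
{\it Step 2. The remaining fluxes.} For $\nu\ge\nu_0$ one has $\|\cN(\psi^P)\|_{C^{0,1/2}}\lesssim\ve(1+\nu)$. By Lemma \ref{moderate} and \eqref{quad}, there is $\ve_0\le\min\{\ve_1,\ve_2\}$ such that for $\ve\le\ve_0$ the same argument gives a solution $\psi=\psi^P+\phi$ with $\|\phi\|_*\le C\ve$. Both $\nu_0$ and $\ve_0$ depend only on $R$.

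In both cases the solution is smooth, with bounded derivatives, by elliptic regularity. The approximate axial velocity is $\gtrsim n$, while $|\phi_y|\lesssim n\|\phi\|_*$. Hence $u^z>0$, which is (i).

\smallskip
{\it Step 3. Far fields.} Fix $\ve$ and $\nu$. Any sequence of translates of $\Bu$ towards one end has a subsequence that converges in $C^\infty_{loc}$ to a bounded axisymmetric solution in a straight pipe. The limit has flux $\Phi$ and $u^z\ge0$. By Theorem \ref{thmSWX} it is the Hagen--Poiseuille flow. So the local $*$-norms of $\psi-\psi^P$ tend to zero at both ends.

Consider the end $z\to+\infty$. Let $\phi$ be $\psi-\psi^P$ multiplied by a cutoff that vanishes for $z\le z_*$ and equals one for $z\ge z_*+1$. Then $\cN'(\psi^P)\phi$ is the sum of a compactly supported function, a function of size $e^{-\ve z}$, and $-J(\psi-\psi^P,\Lambda\phi)$. For large $z_*$ we may change the nozzle in $z<z_*$ so that Lemma \ref{moderate} applies with $\nu_0=\nu$. The bounded function $m(z_0)=\|\phi\|_{*,|z-z_0|<1}$ then satisfies
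\[
m(z_0)\le Ce^{-c'|z_0|}+\frac12\sup_{z_1}e^{-c|z_1-z_0|}m(z_1),\qquad c'=\min\{c,\ve\}.
\]
Iteration gives $m(z_0)\le2Ce^{-c'|z_0|}$. The other end is treated in the same way. Since $\psi^P$ converges exponentially to the Poiseuille stream functions, (ii) follows.

\smallskip
{\it Step 4. The limit of large flux.} As $\nu\to0$, $\delta\to0$ locally uniformly in $z$. So on compact subsets of $\Omega_\ve$ the elements of $\cS$ tend to zero faster than any power of $\delta$. The outer parts $b\tilde y$ and $H$ in Section \ref{sec4} are $O(\delta)$. Hence $\nu\Bu$ converges locally uniformly to the flow with stream function $\psi_E$. It solves the Euler equations because $\Lambda\psi_E$ is constant, and its speed on the wall is positive by \eqref{slip}. This proves (iii).
\end{proof}

\appendix

\section{Some elementary lemmas}\label{app}

\begin{lemma}\label{hardy}
For $2\le p<\infty$, $\eta>0$ and a fixed interval $I=(0,Y_1)$,
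\be\label{H1}
\|f\|_{L^p(I)}^2\le\eta\int_IY|f'|^2\,dY+C_\eta\int_IY^2|f|^2\,dY .
\ee
On a cross section $-a<y<0$,
\be\label{H2}
\int\frac{\xi^2}{r^4}\lesssim\int n^2\xi_y^2\quad\text{if }\xi(0)=0,\qquad\int\frac{\xi^2}{n^2r^4}\lesssim\int\xi_y^2\quad\text{if also }\xi(-a)=0 .
\ee
\end{lemma}

\begin{proof}
If the two integrals in \eqref{H1} are bounded, then $|f|^2\lesssim1+|\log Y|$. So such functions form a precompact set in $L^p(I)$, and \eqref{H1} follows from Ehrling's lemma. The bounds \eqref{H2} are the classical Hardy inequalities at the two endpoints.
\end{proof}

\begin{lemma}\label{dirichlet}
Let $\ell$ be as in \eqref{scales}, or $\ell\equiv1$. Let $m(x)>0$ satisfy $|(\ell\p_x)^km|\lesssim m$ for all $k$, and suppose that $\ve$ and $\ve/\ell$ are small. If $|(\ell\p_x)^k\p_y^jF|\lesssim m$ for all $k,j$, then $\Lambda H=F$ has a solution that vanishes on the wall and the axis and obeys the same bounds.
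\end{lemma}

\begin{proof}
Write $H=r^2h$. Then $\Delta_5h=F$, with $h=0$ on the wall. Since $|m_{zz}|\lesssim(\ve/\ell)^2m$, one has $-\Delta_5\big((2-r^2)m\big)\ge m$. Exhaustion and the maximum principle give a solution with $|h|\lesssim m$. It is unique in this class, as the barrier $(2-r^2)\cosh z$ shows. Schauder estimates bound all its derivatives in $\mathbb R^5$ by $Cm$.

The field $\ell(\p_x+(R'/R)\,r\p_r)$ is tangent to the wall. Its iterated commutators with $\Delta_5$ are operators of order at most two with uniformly bounded smooth coefficients. Applying the previous estimate inductively bounds all powers of this field applied to $h$. A smooth radial function is a smooth function of $r^2$, with corresponding bounds. This gives the lemma.
\end{proof}

\end{document}
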